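\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,fullpage,amsmath,amssymb,hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{empt}[prop]{}
\newtheorem{dfn}[prop]{Definition}
\numberwithin{equation}{prop}

\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rig}{\mathrm{rig}}
\renewcommand{\sp}{\mathrm{sp}}
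\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\CC}{CC}

\begin{document}

\title{Wild ramification and the index theorem for arithmetic $\D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an index theorem in every dimension for overconvergent isocrystals and arithmetic $\D$-modules
having potentially unipotent monodromy. No Frobenius structure is assumed.
Such a coefficient has, after any pullback, the same Euler characteristic as a fixed rational combination
of quasi-finite covers. It follows that its Euler characteristic is determined by its rank and its irregularities along curves,
and is given by a formula of Grothendieck--Ogg--Shafarevich type.
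We also attach to it a characteristic cycle satisfying the index formula and the Milnor formula.

The main tool is a trace formula for automorphisms of finite order acting on the cohomology of
arbitrary perfect complexes of logarithmic crystals.
\end{abstract}

\tableofcontents

\bigskip

Let $\V$ be a complete discrete valuation ring of mixed characteristic $(0,p)$, with field of fractions $K$
and algebraically closed residue field $k$. Let $E$ be an overconvergent isocrystal on a smooth curve $X$ over $k$.
Under non Liouville conditions on the exponents, the index theorem of Christol and Mebkhout \cite{CM} states that
$$\chi_c(X,E)=\rk(E)\,\chi_c(X)-\sum_{x\in\overline X\setminus X}\Irr_x(E).$$
For $\ell$-adic sheaves the corresponding formula has been extended to every dimension.
Deligne proved that the Euler characteristic only depends on the rank and the wild ramification \cite{Il},
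Kato and Saito computed it by a zero-cycle on the boundary \cite{KS}, and Saito computed it by a cycle on the cotangent bundle \cite{Sa}.

The $p$-adic results of this kind that we know in higher dimension need a Frobenius structure.
Berthelot has an index formula for holonomic $F$-complexes on a proper smooth formal scheme,
in terms of a cycle defined by Frobenius descent \cite{B2}.
Over a finite field, one can pass from an overconvergent $F$-isocrystal to an $\ell$-adic companion \cite{Ab,AE,Ke4}.
The second method uses $L$-functions, so it does not apply to a general $F$-isocrystal over an algebraically closed field.

For a subgroup $\Sigma$ of $\Z_p/\Z$ without Liouville numbers, Caro introduced in \cite{C} the isocrystals and the arithmetic $\D$-modules
having \emph{potentially $\Sigma$-unipotent monodromy}. They need not have a Frobenius structure,
and by Kedlaya's semistable reduction theorem \cite{Ke3} they include all overconvergent $F$-isocrystals and all overholonomic $F$-complexes.
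Caro showed that they are overholonomic, so their cohomology is finite dimensional.
In this paper we compute their Euler characteristics.
The main result (see \ref{artin} and \ref{artinD}) is an analogue of Artin's induction theorem.

\begin{thmA}
Let $E$ be an overconvergent isocrystal having potentially $\Sigma$-unipotent monodromy on a variety $X$.
There exist quasi-finite morphisms $X_1,\dots,X_n\to X$ and rational numbers $a_1,\dots,a_n$ such that,
for every morphism of varieties $h\colon Z\to X$,
$$\chi_c(Z,h^*E)=\sum_i a_i\,\chi_c(Z\times_X X_i).$$
The same holds for $\chi(Z,h^!\E)$ when $\E$ is a complex of arithmetic $\D$-modules having potentially $\Sigma$-unipotent monodromy.
\end{thmA}

The $X_i$ and the $a_i$ are computed from the action of wild automorphisms on the fibres of a logarithmic extension.
Theorem A makes $\ell$-adic ramification theory available for these coefficients. We deduce the following (see \ref{conseq}).

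\begin{thmB}
Let $E$ and $\E$ be as in Theorem A.
\begin{enumerate}
\item The number $\chi_c(X,E)$ only depends on the rank of $E$ and on the irregularities of its pullbacks to curves.
If $E$ has constant rank and these irregularities vanish, then $\chi_c(X,E)=\rk(E)\chi_c(X)$.
\item If $E$ has constant rank and $\overline X$ is a projective compactification of $X$, then
$\chi_c(X,E)=\rk(E)\chi_c(X)-\deg\Sw(E)$, where the Swan class $\Sw(E)$ of \ref{GOS} lies in $\mathrm{CH}_0(\overline X\setminus X)_\Q$.
\item If $X$ is smooth, $\E$ has a canonical characteristic cycle $\CC(\E)$ on $T^*X$. It satisfies a Milnor formula for projective morphisms to curves,
and $\chi(X,\E)=(\CC(\E),T^*_XX)$ when $X$ is projective.
\end{enumerate}
\end{thmB}

These are statements about Euler characteristics, with rational coefficients.
We do not claim that the virtual sheaf given by Theorem A can be chosen effective, and we say nothing about individual Betti numbers.

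Deligne's proof starts by reducing modulo $\ell$, which makes the monodromy finite. An isocrystal has no such reduction.
We replace it by two arguments.

The first is a trace formula for perfect complexes of log crystals (Theorem \ref{trace}).
We prove it by induction along de Jong's towers of nodal curves, a device used in the $\ell$-adic setting by Vidal \cite{Vi} (see also \cite{Gu}).
Since the formula has no hypothesis on convergence or exponents, we need to know nothing about the Gauss--Manin connections which occur on the way.
For a smooth curve, we lift the automorphism to characteristic zero by the theorem of Obus--Wewers and Pop (formerly Oort's conjecture),
and we transport the crystal to the lifting by the Frobenius argument of Berthelot and Ogus \cite{BO}.

The second argument shows that, on a large enough Galois alteration, a wild automorphism has the same local trace at all its fixed points (Proposition \ref{datum}).
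The resulting class function plays the role of the Brauer character.
This rests on a theorem of F.~K.~Schmidt on henselian fields, and on a compactness argument with valuations of the kind found in \cite{Vi,LZ}.

\subsection*{Notation and convention}

We put $W=W(k)$ and $K_0=W[1/p]$, and we denote by $\varphi$ the Frobenius of $W$.
The case of a perfect residue field reduces to ours by base change.
We fix a prime $\ell\neq p$, a subgroup $\Sigma\subset\Z_p/\Z$ whose inverse image $\widetilde\Sigma\subset\Z_p$ contains no $p$-adic Liouville number,
and a section $\tau\colon\Sigma\to\widetilde\Sigma$ with $\tau(0)=0$.

A variety is a quasi-projective $k$-scheme. Log structures are fine, and are taken in the \'etale topology.
The \emph{standard log point} is $\Spec k$ with the log structure $k^\times\oplus\N$.
The trace on a complex or on a graded space is the alternating trace.
A \emph{$p$-element} of a finite group is an element whose order is a power of $p$, possibly $1$.

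Let $H$ be a finite group acting faithfully on an integral projective variety $X$.
A \emph{Galois alteration} of $(X,H)$ is a projective alteration $Y\to X$, together with a finite group $G$ acting faithfully on $Y$
and a compatible surjection $G\to H$, such that $k(Y)^G/k(X)^H$ is purely inseparable.
The kernel of $G\to H$ then acts simply transitively on the fibres above the closed points of some dense open subset of $X$.

\section{A trace formula for logarithmic crystals}

\subsection{Perfect crystals and local traces}

\begin{empt}[Perfect crystals]\label{perf}
Let $X$ be a log scheme of finite type over $k$.
A \emph{perfect crystal} $\FF$ on $X$ is a perfect complex on the big log crystalline site of $X/W$ (see \cite[\S5]{K1}, \cite[1.11]{Be}).
It has a value $\FF_T$, a perfect complex, on every divided power thickening $T$ of a log scheme over $X$,
and these values are compatible with derived pullbacks.
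By passing to the limit we also evaluate it on $p$-adic formal thickenings.
We write $H^*(X,\FF)$ for its crystalline cohomology tensored with $\Q$.
Morphisms of perfect crystals are taken after tensoring the groups of morphisms with $\Q$.

We use two standard facts (see \cite[\S6]{K1}, \cite[1.8, 1.11]{Be}).
\begin{enumerate}
\item If $\X$ is a log smooth lifting of $X$ over a $p$-adic divided power base, crystalline cohomology is the de Rham cohomology of $\FF_\X$.
In particular it has a finite filtration with graded pieces $\R\Gamma(\X,\FF_\X\otimes\omega^i_\X)[-i]$, functorial in the lifting.
Here $\omega^i$ denotes logarithmic forms.
\item If $f$ is log smooth, integral, separated and of finite type, then $\R f_*\FF$ commutes with base change between thickenings.
\end{enumerate}
\end{empt}

\begin{lem}\label{push}
Let $f\colon Y\to S$ be a proper, log smooth and integral morphism of saturated log smooth $k$-schemes.
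If $\FF$ is a perfect crystal on $Y$, then $\R f_*\FF$ is a perfect crystal on $S$.
\end{lem}

\begin{proof}
Every thickening maps locally to a log smooth lifting of $S$ over some $W/p^n$.
By base change, it is enough to show that the value on such a lifting is perfect. This can be checked modulo the nilpotent ideal $(p)$.
There the value is a finite extension of shifts of the complexes $\R f_*(\FF_Y\otimes\omega^i_{Y/S})$.
These are perfect because $f$ is proper and flat.
\end{proof}

\begin{empt}[The perfect crystal of a log isocrystal]\label{lattice}
Let $Y$ be a smooth variety with the log structure of a strict normal crossing divisor,
and let $\LL$ be a locally free log convergent isocrystal on $Y/W$.
By \cite[5.3.1]{Sh1} and \cite[3.1.1]{Sh2}, $\LL$ is represented up to isogeny by a coherent crystal with the same rational cohomology.
We may assume that its value on local log smooth liftings has no $p$-torsion.

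This value is a perfect complex, since the liftings are regular.
The divided power envelopes of the diagonals are flat over the liftings modulo each $p^n$.
Hence the descent datum of the crystal is also a derived descent datum, and it defines a perfect crystal with the same cohomology.
We still denote it by $\LL$.
The value is locally free after inverting $p$, so the higher Tor sheaves of any pullback are killed by a fixed power of $p$.
Thus, up to isogeny, this construction commutes with pullback between such log schemes.
\end{empt}

\begin{dfn}\label{localtrace}
Let $X$ be a log scheme of finite type over $k$ and let $x$ be a closed point, endowed with the induced log structure $M_x$.
Its \emph{Teichm\"uller lifting} $\widetilde x$ is $\Spf W$ with the log structure $M_x\oplus_{k^\times}W^\times$, in which every non-unit maps to $0$.
It is functorial in the log point $x$.

Let $\sigma$ be an automorphism of $X$, let $\FF$ be a perfect crystal, and let $u\colon\sigma^*\FF\to\FF$ be a morphism.
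\begin{enumerate}
\item If $\sigma(x)=x$, then $\sigma$ acts on $\widetilde x$, and $u$ induces an endomorphism of $\FF_{\widetilde x}\otimes\Q$.
We denote its trace by $\tr_x(u)\in K_0$.
\item We say that $x$ is \emph{log fixed} if it is the image of a morphism $z\to X$ from the standard log point which is invariant under $\sigma$.
\end{enumerate}
If $h\colon X'\to X$ is equivariant and $x'$ is a fixed point, then $\tr_{x'}(h^*u)=\tr_{h(x')}(u)$. If $x'$ is log fixed, so is $h(x')$.
\end{dfn}

\begin{lem}\label{tame}
Let $Y$ be a saturated log smooth $k$-scheme, and let $Y^\circ$ be the open subset where the log structure is trivial.
Let $\sigma$ be an automorphism of order $m$ prime to $p$. If $\sigma$ has a log fixed point, then it has a fixed point in $Y^\circ$.
\end{lem}

\begin{proof}
Let $(A,\mathfrak m)$ be the completed local ring at a log fixed point. Let $M$ be its log structure, and put $Q=M/(1+\mathfrak m)$.
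The splittings of $M^{\mathrm{gp}}\to Q^{\mathrm{gp}}$ which are the identity on $k^\times$ form a torsor under
$\mathrm{Hom}(Q^{\mathrm{gp}}/k^\times,1+\mathfrak m)$. This group is uniquely $m$-divisible, so there is an equivariant splitting.

Choose $t_1,\dots,t_r\in\mathfrak m$ which span a $\sigma$-stable subspace and lift a regular system of parameters of $A/(Q\setminus k^\times)$.
By \cite[3.2]{K2}, we have $A=k[[Q]][[t_1,\dots,t_r]]$, where $k[[Q]]$ is the completed monoid algebra in which $k^\times\subset Q$ is identified with the scalars.
The invariant log point gives an invariant local homomorphism $Q\to k^\times T^{\N}$.
Sending the $t_i$ to $0$, we get an invariant homomorphism $A\to k[[T]]$ which kills no element of $Q$.
Hence the fixed locus of $\sigma$ meets $Y^\circ$.
\end{proof}

\subsection{The case of curves}

By a \emph{marked curve} we mean a smooth projective curve with the log structure given by finitely many disjoint sections.
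A point of a marked curve over $k$ is log fixed when it is fixed and unmarked,
or when it is fixed and marked and $\sigma$ acts trivially on its tangent line.
In both cases $\sigma$ acts trivially on the induced log point.

\begin{lem}\label{frob}
Let $R$ be the ring of integers of a finite extension of $K_0$. Let $X$ be a marked curve over $R/p$, with relative Frobenius $F\colon X\to X'$.
For every perfect crystal $\G$ on $X'/R$, the map $\R\Gamma(X'/R,\G)\to\R\Gamma(X/R,F^*\G)$ is an isomorphism after inverting $p$.
\end{lem}

\begin{proof}
By the Mayer--Vietoris sequence we may replace $X$ by an affine open subset with an \'etale coordinate $t$ such that $d\log t$ is a basis of $\omega^1$.
Lift $X$ and $X'$, and lift $F$ by $t'\mapsto t^p$. Then $\O_X$ has the basis $1,t,\dots,t^{p-1}$ over $\O_{X'}$, and likewise on the liftings.
Let $G$ be the complex of sections of $\G$ on the lifting of $X'$, and let $\nabla$ be the action of $t'\partial/\partial t'$.
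Our map is
$$[\,G\xrightarrow{\ \nabla\ }G\,]\longrightarrow\bigoplus_{a=0}^{p-1}\,[\,G\xrightarrow{\ a+p\nabla\ }G\,],$$
given by $(1,p)$ into the summand $a=0$. For $a\neq0$ the map $a+p\nabla$ is invertible, because $G$ is $p$-complete.
\end{proof}

\begin{prop}\label{smoothcurve}
Let $C$ be a connected marked curve over $k$, with an automorphism $\sigma$ of finite order.
Let $\FF$ be a perfect crystal on $C$, and let $u\colon\sigma^*\FF\to\FF$.
If $\tr_x(u)=0$ at every log fixed point $x$, then $\Tr(u\,|\,H^*(C,\FF))=0$.
\end{prop}

\begin{proof}
a) \emph{Lifting the curve.}
By \cite{OW,Po}, an action of a finite cyclic group on a smooth projective curve over $k$ lifts to characteristic zero.
So there is a smooth projective lifting $\fC$ over the ring of integers $R$ of a finite extension of $K_0$,
with an automorphism of the same order lifting $\sigma$. We still call it $\sigma$, and we enlarge $R$ when necessary.

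If $\sigma^a\neq1$, its fixed scheme in $\fC$ is locally defined by one equation which is nonzero on $C$. It is therefore finite and flat over $R$.
Hence every marked point lifts to a section with the same stabilizer.
Doing this for one point of each orbit, we lift the marking to a $\sigma$-stable marking $\fD$ of $\fC$.

b) \emph{Transporting the crystal.}
Put $\fC_1=\fC\otimes R/p$. Choose $N$ such that $p^N$ is at least the ramification index of $R$.
The $N$th power of the absolute Frobenius of the log scheme $\fC_1$ factors through an equivariant morphism $\rho\colon\fC_1\to C$,
which lies over $\varphi^N\colon W\to R$.
The induced morphism $\fC_1\to C\otimes_{k,\varphi^N}R/p$ is the $N$th iterate of the relative Frobenius.
By base change and Lemma \ref{frob}, we get an equivariant isomorphism
$$H^*(C,\FF)\otimes_{W,\varphi^N}R\cong H^*(\fC_1/R,\rho^*\FF).$$
Let $M$ be the value of $\rho^*\FF$ on the completion of $\fC$. It is a perfect complex, and it is algebraizable. By \ref{perf}.1,
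\begin{equation}\label{twoterms}
\varphi^N\Tr(u\,|\,H^*(C,\FF))=\Tr(u\,|\,\R\Gamma(\fC_\Q,M))-\Tr(u\,|\,\R\Gamma(\fC_\Q,M\otimes\omega^1)).
\end{equation}

c) \emph{The right hand side of \eqref{twoterms} is an integral combination of numbers $\Tr(u\,|\,M_\xi)$,
where $\xi\in\fC(R)$ is fixed by $\sigma$ and is not one of the marked sections.}

If $\sigma=1$, write $\omega^1$ as the line bundle of a divisor of $\fC_\Q$ disjoint from $\fD_\Q$, and use the additivity of traces.
If $\sigma\neq1$, its fixed points on $\fC_\Q$ are simple.
By the coherent Lefschetz formula \cite[III, 6.12]{SGA5}, the right hand side of \eqref{twoterms} equals
$$\sum_{\sigma\xi=\xi}\Tr(u\,|\,M_\xi)\,\frac{1-\lambda'_\xi}{1-\lambda_\xi},$$
where $\lambda_\xi$ and $\lambda'_\xi$ are the eigenvalues of $\sigma$ on the fibres of $\Omega^1$ and $\omega^1$.
We have $\lambda'_\xi=1$ when $\xi$ is marked, and $\lambda'_\xi=\lambda_\xi$ otherwise. This proves the claim.

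d) \emph{These numbers vanish.}
Let $\xi$ be as in c), and let $x\in C$ be its specialization.
Suppose that $x$ is marked, and let $t$ be a local equation of $\fD$.
Since $t(\xi)\neq0$, the unit $\sigma^*t/t$ takes the value $1$ at $\xi$.
So, whether or not $x$ is marked, $\sigma$ acts trivially on $\xi$ with its induced log structure, and $x$ is log fixed.

Thus $u$ restricts to an endomorphism of the perfect crystal $\FF|_x$. Its trace is an element of $H^0(x/W,\O)\otimes\Q$.
We have $H^0(x/W,\O)=W$. Indeed, for a marked point this is the kernel of $t\,d/dt$ on the completed divided power algebra $W\langle t\rangle$.
Hence the trace is the constant $\tr_x(u)=0$.
Finally, the restriction of $\rho$ to $\xi\otimes R/p$ factors through $x$.
So $\Tr(u\,|\,M_\xi)$ is the value of this constant on the thickening $\xi$, and it is zero.
\end{proof}

\begin{empt}\label{logcurve}
Let $z$ be the standard log point, and let $e$ be the generator of its monoid.
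A \emph{log curve} over $z$ is a proper log scheme $X$ over $z$ which, \'etale locally, is strict and \'etale over one of the following models:
\begin{itemize}
\item $\Spec k[s]$, with the monoid generated by $e$;
\item $\Spec k[s]$, with the monoid generated by $e$ and $s$ (a marked point);
\item $\Spec k[s,t]/(st)$, with the monoid generated by $e,s,t$ and the relation $st=e^n$, for some $n\geq1$ (a node).
\end{itemize}
The same formulas over $W$ define local log smooth liftings over $\widetilde z$.
\end{empt}

\begin{prop}\label{nodalcurve}
Let $X$ be a log curve over $z$, with a $z$-automorphism $\sigma$ of finite order.
Let $\FF$ be a perfect crystal on $X$, and let $u\colon\sigma^*\FF\to\FF$.
If $\tr_x(u)=0$ at every log fixed point $x$, then $\Tr(u\,|\,H^*(X/\widetilde z,\FF))=0$.
\end{prop}

\begin{proof}
a) Let $X'$ be the normalization of $X$, let $S$ be the set of nodes, and let $S'$ be its inverse image in $X'$.
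Let $Z$ be one of $X,X',S,S'$, with the log structure $M_Z$ induced by that of $X$.
Consider the objects $U\hookrightarrow T$ of the crystalline site of $Z/\widetilde z$ with the following property:
if a local section of $M_Z$ maps to $0$ in $\O_Z$, then its liftings to $M_T$ map to $0$ in $\O_T$.
They form a sieve. Let $\Gamma_Z$ be the cohomology complex of $\FF$ on this sieve.
For $Z=X$ the condition is automatic, so $\Gamma_X=\R\Gamma(X/\widetilde z,\FF)$.

We compute $\Gamma_Z$ locally, using a lifting $\X$ as in \ref{logcurve}.
The branches $s=0$ and $t=0$, and their intersection, give a lifting $\mathfrak Z\to\X$ of $Z\to X$.
An object of the sieve maps locally to $\X$ by log smoothness, and this map factors through $\mathfrak Z$ by the defining property.
On the envelopes of the diagonals of $\X$, the different pullbacks of $s$ agree up to units, and so do those of $t$.
So the self-products of $\mathfrak Z$ in the sieve are the pullbacks of these envelopes to $\mathfrak Z$.
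The Poincar\'e lemma then shows that $\Gamma_Z$ is computed locally by
\begin{equation}\label{localDR}
[\,\FF_{\mathfrak Z}\longrightarrow\FF_{\mathfrak Z}\otimes\omega^1_{\X/\widetilde z}\,].
\end{equation}
Since $\O_\X=\O_{\X'}\times_{\O_{\mathfrak S'}}\O_{\mathfrak S}$, and $\O_{\X'}\to\O_{\mathfrak S'}$ is surjective,
the restriction maps give an equivariant exact triangle
$$\Gamma_X\longrightarrow\Gamma_{X'}\oplus\Gamma_S\longrightarrow\Gamma_{S'}\longrightarrow\Gamma_X[1].$$
It remains to show that $u$ has trace zero on $\Gamma_S$, $\Gamma_{S'}$ and $\Gamma_{X'}$.
Only the connected components which are stable under $\sigma$ contribute.

b) Let $x$ be a fixed point of $S$ or $S'$. We can take $\mathfrak Z=\widetilde x$, on which $\sigma$ acts.
If $\sigma$ preserves the two branches, it acts trivially on the fibre of $\omega^1$, and \eqref{localDR} has trace zero.

Otherwise $\sigma$ acts by $-1$ on this fibre, and the trace is $2\tr_x(u)$.
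In this case $\sigma^*s=\lambda t$ and $\sigma^*t=\lambda^{-1}s$ in $M_x$, for some $\lambda\in k^\times$.
Choose $\mu$ with $\mu^2=\lambda$. The formulas
$$e\mapsto e'^2,\qquad s\mapsto\mu\, e'^n,\qquad t\mapsto\mu^{-1}e'^n$$
define an invariant morphism to $x$ from the standard log point with generator $e'$. So $x$ is log fixed and $\tr_x(u)=0$.

c) Let $C$ be a component of $X'$ stable under $\sigma$.
Let $C^\sharp$ be the marked curve obtained by marking the points above the nodes and above the marked points of $X$.
The local models show that $M_{C^\sharp}$ is the sheaf of sections of $M_C$ with nonzero image in $\O_C$, and that
$$M_C^{\mathrm{gp}}=M_{C^\sharp}^{\mathrm{gp}}\times e^{\Z},\qquad M_C\subset M_{C^\sharp}^{\mathrm{gp}}\times e^{\N}.$$
Let $T$ be an object of the crystalline site of $C^\sharp/W$.
Consider the submonoid of $M_T^{\mathrm{gp}}\times e^\N$ generated by $M_T$ and by all the liftings of sections of $M_C$.
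We make it a log structure by sending the elements of positive degree in $e$ to $0$.
This defines an equivariant functor from the crystalline site of $C^\sharp/W$ to the sieve of a).

Restricting $\FF$ along this functor gives a perfect crystal $\FF^\sharp$ on $C^\sharp$ and a map $\Gamma_C\to\R\Gamma(C^\sharp/W,\FF^\sharp)$.
This map is an isomorphism, since both sides are computed locally by \eqref{localDR}.
The functor respects Teichm\"uller liftings, hence local traces.
At a log fixed point of $C^\sharp$, the automorphism $\sigma$ acts trivially on the fibre of $M_C^{\mathrm{gp}}$, so the image of this point in $X$ is log fixed.
We conclude by Proposition \ref{smoothcurve}.
\end{proof}

\subsection{Pluri-nodal varieties}

\begin{empt}\label{plurinodal}
A \emph{pluri-nodal variety} is a tower $Y=Y^{(d)}\to\dots\to Y^{(0)}=\Spec k$, with closed subsets $D^{(i)}\subset Y^{(i)}$, of the following kind.
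We have $D^{(0)}=\emptyset$. Each $f_i\colon Y^{(i)}\to Y^{(i-1)}$ is a projective semistable curve which is smooth outside $D^{(i-1)}$.
It carries a nonempty finite set of disjoint sections into its smooth locus, and $D^{(i)}$ is the union of these sections and of $f_i^{-1}(D^{(i-1)})$.
An automorphism of $Y$ means a compatible system of automorphisms of the $Y^{(i)}$ which permute the sections.

We give $Y^{(i)}$ the log structure defined by $D^{(i)}$.
At a node, $f_i$ has an equation $st=a$ where $a$ is invertible outside $D^{(i-1)}$.
So, by induction, the $Y^{(i)}$ are saturated and log smooth, and the $f_i$ are log smooth and integral.
The pullback of $f_i$ to a standard log point is a log curve.
The open subset $Y^\circ=Y\setminus D^{(d)}$ is smooth and affine.
Adding the inverse images of all the sections, we get an effective Cartier divisor $\Delta$ with support $D^{(d)}$, invariant under all automorphisms.

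We will use de Jong's theorem \cite[5.9]{dJ2}:
an integral projective variety with a faithful action of a finite group has a Galois alteration $(Y,G)$ in which $Y$ is pluri-nodal,
$G$ acts on the tower, and $Y^\circ$ maps into a prescribed dense open subset.
(To have at least one section at each stage, enlarge the closed subset given at that stage of the construction.)
\end{empt}

\begin{thm}\label{trace}
Let $Y$ be a pluri-nodal variety with an automorphism $\sigma$ of finite order.
Let $\FF$ be a perfect crystal on $Y$, let $u\colon\sigma^*\FF\to\FF$, and let $c\in K_0$.
If $\tr_x(u)=c$ at every log fixed point $x$, then
$$\Tr(u\,|\,H^*(Y,\FF))=c\,\Tr(\sigma\,|\,H^*(Y,\O)).$$
\end{thm}

\begin{proof}
Replacing $(\FF,u)$ by $(\FF\oplus\O[1],u\oplus c)$, we may assume that $c=0$.
We argue by induction on the length $d$ of the tower. The case $d=0$ is clear.

Put $f=f_d$ and $S=Y^{(d-1)}$. By Lemma \ref{push}, $\G=\R f_*\FF$ is a perfect crystal on $S$.
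The morphism $u$ induces $v\colon\sigma^*\G\to\G$, and $H^*(Y,\FF)=H^*(S,\G)$.
Let $s$ be a log fixed point of $S$, and let $z\to S$ be an invariant standard log point with image $s$.
Then $\sigma$ acts on the log curve $Y_z$ over $z$, and by base change
$$\tr_s(v)=\Tr(u\,|\,H^*(Y_z/\widetilde z,\FF)).$$
The log fixed points of $Y_z$ map to log fixed points of $Y$. So this trace vanishes by Proposition \ref{nodalcurve},
and the induction hypothesis applies to $(\G,v)$.
\end{proof}

\section{The wild character of an isocrystal}

In this section and in \ref{rigtrace} we assume that $\V=W$. We return to the general case in \ref{induction}.

\subsection{Local traces of wild automorphisms}

\begin{empt}\label{setup}
Let $X$ be a smooth integral variety with a projective compactification $\overline X$.
Let $E$ be an overconvergent isocrystal on $X$ having potentially $\Sigma$-unipotent monodromy.
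This means that $E$ has $\Sigma$-unipotent monodromy on some alteration of $\overline X$ which is smooth with strict normal crossing boundary \cite[3.2.2]{C}.
Both properties are stable under pullback \cite[3.1.8, 3.2.4]{C}.

By \cite[7.3]{dJ1}, this alteration is dominated by a Galois alteration $(Y_0,G_0)$ of $(\overline X,1)$ of the following kind.
The variety $Y_0$ is smooth. The inverse image of $\overline X\setminus X$ is contained in a $G_0$-stable strict normal crossing divisor $D_0$.
Two distinct components of $D_0$ in the same orbit are disjoint.

By Shiho's theorem \cite[3.16]{Sh3}, restriction is an equivalence between locally free log convergent isocrystals with exponents in $\tau(\Sigma)$
and overconvergent isocrystals having $\Sigma$-unipotent monodromy.
So the pullback of $E$ extends to such a log isocrystal $\LL$ on $(Y_0,D_0)$, and the action of $G_0$ extends to $\LL$.
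For $g\in G_0$ and a closed point $x$ of the fixed locus $Y_0^g$, we write $\tr_x(g,\LL)$ for the local trace.
\end{empt}

\begin{lem}\label{constant}
Let $g\in G_0$ be a $p$-element.
\begin{enumerate}
\item The number $\tr_x(g,\LL)$ is an integer. It does not change when $g$ is replaced by another generator of $\langle g\rangle$, or $\LL$ by its dual.
\item It only depends on the connected component of $Y_0^g$ containing $x$.
\item It equals $\rk(E)$ if $x$ lies above $X$.
\end{enumerate}
\end{lem}

\begin{proof}
1) It is the trace of an automorphism of $p$-power order of a $K_0$-vector space.
The cyclotomic polynomials of $p$-power order are irreducible over $K_0$, so this representation of $\langle g\rangle$ is defined over $\Q$.

2) Two closed points of a connected component are joined by a chain of curves.
So let $\Gamma$ be a smooth connected curve mapping to $Y_0^g$, with the induced log structure.
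The components of $D_0$ which meet $Y_0^g$ are stable under $g$.
If $t$ is a local equation of one of them, the restriction of the unit $g^*t/t$ to $\Gamma$ is a root of unity of $p$-power order, hence is $1$.
So $g$ acts trivially on the log scheme $\Gamma$, and it induces an automorphism of finite order of $\LL|_\Gamma$.

Let $x$ be a closed point of $\Gamma$. Take an affine neighbourhood with a parameter $T$ vanishing only at $x$,
and with a chart whose generators map to $0$ or to a unit times a power of $T$.
Lift this neighbourhood to a smooth formal curve over $W$, and lift the chart by elements of the same form.
The value of $\LL$ on the lifting is a vector bundle on a connected smooth affinoid. The trace of an automorphism of finite order of this bundle is constant.
Every closed point of the neighbourhood lifts to a $W$-point on which the non-units of the log structure vanish,
and such a point is isomorphic to the Teichm\"uller lifting. Hence the local trace is locally constant on $\Gamma$.

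3) Above $X$, the pullback of $E$ is a logarithmic extension with exponents $0$. So it coincides with $\LL$, equivariantly, by Shiho's theorem.
The action of $g$ on its fibre at a fixed point is trivial.
\end{proof}

\subsection{Separation of the fixed loci}

The local traces on two different components of $Y_0^g$ need not agree. We separate these components by a further alteration.

\begin{lem}\label{separate}
Let $(Y_0,G_0)$ be a Galois alteration of $(\overline X,1)$.
It is dominated by a normal Galois alteration $(Y_1,G)$ of $(\overline X,1)$ with the following property:
for every $g\in G$, with image $g_0\in G_0$, the image of $Y_1^g$ is contained in a single connected component of $Y_0^{g_0}$.
\end{lem}

\begin{proof}
Let $\Omega$ be an algebraic closure of $k(Y_0)$.
The normal Galois alterations $(Y_\alpha,G_\alpha)$ which dominate $(Y_0,G_0)$, with function field in $\Omega$, form a cofiltered system.
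The limit of the $G_\alpha$ is $\mathrm{Aut}(\Omega/k(X))$. The limit of the $Y_\alpha$ is the space of valuation rings of $\Omega$ containing $k$.

Let $B_\alpha$ be the set of triples $(g,y,y')$, where $g\in G_\alpha$ and $y,y'$ are points of the scheme $Y_\alpha^g$
whose images lie in different connected components of $Y_0^{g_0}$.
These sets are compact for the constructible topology, and the transition maps are continuous.
Suppose that none of them is empty. Then their limit is not empty.
So there are $g\in\mathrm{Aut}(\Omega/k(X))$ and two valuation rings $A,A'$ of $\Omega$ such that
$g$ stabilizes both, $g$ acts trivially on their residue fields, and their centres on $Y_0$ lie in different components of $Y_0^{g_0}$.

Let $A''$ be the valuation ring generated by $A$ and $A'$, and let $\kappa$ be its residue field.
We claim that $g$ acts trivially on $\kappa$. This is clear if $A''$ equals $A$ or $A'$.
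Otherwise, $A$ and $A'$ induce two independent nontrivial valuations on the algebraically closed field $\kappa$.
The orbits of $g$ in $\kappa$ are finite, so $\kappa/\kappa^g$ is Galois, with group topologically generated by $g$.
Since $g$ fixes the two valuations, their restrictions to $\kappa^g$ are henselian.
These restrictions are still independent, since a common nontrivial coarsening would extend uniquely to $\kappa$.
By the theorem of F.~K.~Schmidt \cite[4.4.1]{EP}, a field with two independent nontrivial henselian valuations is separably closed.
Hence $\kappa^g=\kappa$, as claimed.

The centre of $A''$ on $Y_0$ therefore belongs to $Y_0^{g_0}$. It specializes to the centres of both $A$ and $A'$. This is a contradiction.
\end{proof}

\begin{prop}\label{datum}
With the notation of \ref{setup}, there exist a normal Galois alteration $(Y_1,G)$ dominating $(Y_0,G_0)$ and a function $c\colon G\to\Z$ such that:
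\begin{enumerate}
\item if $g$ is a $p$-element and $x\in Y_0$ is the image of a closed point of $Y_1^g$, then $\tr_x(g_0,\LL)=c(g)$;
\item if $g$ is not a $p$-element, or if $Y_1^g$ is empty, then $c(g)=0$;
\item $c=\sum_H a_H\,\mathrm{Ind}_H^G1$ for some $a_H\in\Q$, where $H$ runs through the cyclic $p$-subgroups of $G$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $(Y_1,G)$ as in Lemma \ref{separate}. By Lemma \ref{constant}, conditions 1 and 2 define a function $c$,
and $c(g)$ only depends on the conjugacy class of the subgroup $\langle g\rangle$.
For a cyclic $p$-subgroup $H$, the character $\mathrm{Ind}_H^G1$ has the same invariance.
It vanishes outside the conjugates of $H$, and it is nonzero on the generators of $H$.
Property 3 follows by decreasing induction on the order of $H$.
\end{proof}

\begin{dfn}\label{wildchar}
We call $c$ a \emph{wild character} of $E$. We have $c(1)=\rk(E)$.
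We also fix a dense open subset $U\subset X$ whose inverse image $U'\subset Y_1$ is finite over $U$ and maps into $Y_0\setminus D_0$,
and such that $G$ acts simply transitively on the fibres of $U'(k)\to U(k)$.
\end{dfn}

\section{Euler characteristics}

\subsection{Complements on rigid cohomology}

\begin{empt}\label{rigfacts}
We recall four properties of rigid cohomology with coefficients in an overconvergent isocrystal $E$.
They do not involve Frobenius, and they are functorial for isomorphisms. We write $H^*_c$ for rigid cohomology with compact support.
\begin{enumerate}
\item \emph{Excision.} A closed subset and its complement give a long exact sequence for $H_c^*$ \cite[8.2]{LS}.

\item \emph{Duality.} Let $Z$ be smooth, affine and of pure dimension $d$.
If one of $H^*_c(Z,E)$ and $H^{*}_\rig(Z,E^\vee)$ is finite dimensional, then so is the other, and the Poincar\'e pairing into $K[-2d]$ is perfect.
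Indeed, by Serre duality on a smooth affinoid dagger space \cite[\S4]{GK},
they are computed by a complex of nuclear Fr\'echet spaces and by its strong dual.
If either has finite dimensional cohomology, its differentials are strict by the open mapping theorem, and duality commutes with cohomology
(compare \cite{B1}, \cite[\S9]{Ke2}).

\item \emph{Descent.} Let $Z'\to Z$ be finite. Let $N$ be a finite group of $Z$-automorphisms of $Z'$ acting simply transitively on the fibres of $Z'(k)\to Z(k)$.
Then $H^*_\rig(Z,E)=H^*_\rig(Z',E)^N$. This follows from proper cohomological descent \cite{Ts}, since the reduced \v Cech nerve is $N^\bullet\times Z'_{\mathrm{red}}$.

\item \emph{Logarithmic comparison.} Let $Y$ be smooth and projective, with a strict normal crossing divisor $D$.
Let $\LL$ be a locally free log convergent isocrystal on $(Y,D)$.
Suppose that its exponents and their differences are not Liouville numbers, and that no exponent is a positive integer.
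Then $H^*(Y,\LL)\to H^*_\rig(Y\setminus D,\LL)$ is an isomorphism.
The assertion is local on $Y$, where it is \cite[1.1.1]{CT}.
\end{enumerate}
\end{empt}

\begin{lem}\label{quotient}
In \ref{rigfacts}.3, suppose that $Z$ and $Z'$ are smooth and affine, and that $H_c^*(Z',E)$ is finite dimensional.
Then $H_c^*(Z,E)$ is finite dimensional. If $\sigma$ is an automorphism of $(Z,E)$ which lifts to an automorphism $\sigma'$ of $Z'$ normalizing $N$, then
$$\Tr(\sigma\,|\,H^*_c(Z,E))=\frac1{|N|}\sum_{\nu\in N}\Tr(\nu\sigma'\,|\,H^*_c(Z',E)).$$
\end{lem}

\begin{proof}
Apply descent to $E^\vee$, and use duality on $Z'$ and on $Z$.
\end{proof}

\subsection{The trace formula in rigid cohomology}\label{rigtrace}

We keep the notation of \ref{setup}, \ref{datum} and \ref{wildchar}. We still write $E$ for its pullback to any variety over $U$.

\begin{thm}\label{main}
Let $Z$ be a variety with an automorphism $\sigma$ of finite order.
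Let $h\colon Z\to U'$ be a morphism and let $g\in G$ be such that $h\sigma=gh$.
Then $H^*_c(Z,E)$ is finite dimensional, and
\begin{equation}\label{mainformula}
\Tr(\sigma\,|\,H_c^*(Z,E))=c(g)\,\Tr(\sigma\,|\,H^*_c(Z,\Q_\ell)).
\end{equation}
The same formula holds for $E^\vee$.
\end{thm}

\begin{proof}
We only use two properties of the equivariant log isocrystal $\LL$: its exponents lie in $\widetilde\Sigma$, and it satisfies \ref{datum}.1.
Both are shared by $\LL^\vee$. So the last assertion needs no separate proof.

I) \emph{The pluri-nodal case.}
Suppose that $Z=Y^\circ$ for a pluri-nodal variety $Y$, that $\sigma$ is an automorphism of $Y$, and that $h$ extends to $Y\to Y_1$.
We prove the finiteness, and we prove \eqref{mainformula} with $H_c^*(Z,K_0)$ in place of $H^*_c(Z,\Q_\ell)$.

a) The morphism $h_0\colon Y\to Y_0$ sends $Y^\circ$ into $Y_0\setminus D_0$, so it is a morphism of log schemes.
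The divisor $\Delta$ of \ref{plurinodal} is defined by a global section of $M_Y/\O_Y^\times$.
Hence $\O(\Delta)$ is an equivariant log crystal and log convergent isocrystal of rank one, trivial on $Y^\circ$.
If $t$ is a local equation of $\Delta$, the unit $\sigma^*t/t$ takes the value $1$ at a log fixed point. So the local trace of $\O(\Delta)$ there is $1$.
For $n\geq0$, put $\FF=h_0^*\LL^\vee\otimes\O(n\Delta)$.

We claim that the local trace of $\FF$ at every log fixed point is $c(g)$.
If $g$ is a $p$-element, this follows from \ref{datum}.1 and \ref{constant}.1.
Otherwise, some power of $\sigma$ has order prime to $p$ and lies over a nontrivial element of $G$.
This power has no fixed point in $Y^\circ$, because $G$ acts freely on $U'$.
By Lemma \ref{tame}, it has no log fixed point. So $\sigma$ has none, and the claim is empty.
Theorem \ref{trace} now gives
\begin{equation}\label{onY}
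\Tr(\sigma\,|\,H^*(Y,\FF))=c(g)\,\Tr(\sigma\,|\,H^*(Y,\O)).
\end{equation}

b) By functorial resolution of toric singularities \cite[\S3]{IT}, there is an equivariant composite of log blow-ups $\pi\colon Y'\to Y$
such that $Y'$ is smooth and $Y'\setminus Y^\circ$ is a strict normal crossing divisor.
Locally on $Y$, the morphism $\pi$ is pulled back from a subdivision of a cone.
So it lifts to the log smooth liftings, where it is log \'etale and satisfies $\R\pi_*\O=\O$ \cite[11.3]{K2}.
By \ref{perf}.1 and the projection formula, $H^*(Y,\FF)=H^*(Y',\pi^*\FF)$.

By \ref{lattice}, $\pi^*\FF$ comes from a locally free log convergent isocrystal which extends $E^\vee$.
Its exponents along a boundary component are of the form $\alpha-nm$.
Here $m\geq1$ is the multiplicity of the component in $\pi^*\Delta$, and $\alpha$ runs through finitely many integral combinations of exponents of $\LL$.
These exponents and their differences lie in the group $\widetilde\Sigma$. For $n$ large, none of the exponents is a positive integer.
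By \ref{rigfacts}.4 we get $H^*(Y,\FF)=H^*_\rig(Y^\circ,E^\vee)$. In the same way $H^*(Y,\O)=H^*_\rig(Y^\circ,K_0)$.
These spaces are finite dimensional by Lemma \ref{push}, and $Y^\circ$ is smooth and affine.
We conclude by applying duality to \eqref{onY} for $\sigma^{-1}$, since $c(g^{-1})=c(g)$.

II) \emph{The general case}, still with $K_0$ in place of $\Q_\ell$.
We use induction on $\dim Z$. By excision and the induction hypothesis, the assertion for $Z$ is equivalent to the assertion for any dense $\sigma$-stable open subset.
So we may assume that $Z$ is smooth and affine.
The components which are moved by $\sigma$ contribute to neither trace, and their finiteness is covered by the case $\sigma=1$.
So we may also assume that $Z$ is integral.

Choose a projective compactification $\overline Z$ to which $\sigma$ extends, and such that $h$ extends to $\overline Z\to Y_1$.
Take a pluri-nodal Galois alteration $(Y,G')$ of $(\overline Z,\langle\sigma\rangle)$ such that $Y^\circ$ maps into $Z$.
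By I), the assertion holds for $(Y^\circ,\sigma')$ for every $\sigma'\in G'$ above $\sigma$.
Hence it holds for every dense $G'$-stable open subset of $Y^\circ$.
In particular it holds for the inverse image of a small enough $\sigma$-stable affine open subset of $Z$.
We conclude by Lemma \ref{quotient}, applied to $E$ and to the constant isocrystal.

III) It remains to check that $\Tr(\sigma\,|\,H^*_c(Z,K_0))=\Tr(\sigma\,|\,H^*_c(Z,\Q_\ell))$ for any automorphism of finite order of any variety.
This is well known. The induction of II) applies to both theories, and it reduces the equality to the smooth projective variety $Y'$ of I)b).
There both sides equal the intersection number of the graph of $\sigma$ with the diagonal.
\end{proof}

\subsection{Artin induction}\label{induction}

From now on $\V$ is arbitrary.
We say that an overconvergent isocrystal on a possibly singular variety has potentially $\Sigma$-unipotent monodromy
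if this holds on the strata of some smooth stratification.
We denote by $\chi_c(Z)$ the Euler characteristic of $H_c^*(Z,\Q_\ell)$.

\begin{thm}\label{artin}
Let $E$ be an overconvergent isocrystal on a variety $X$, having potentially $\Sigma$-unipotent monodromy.
There exist quasi-finite morphisms $X_i\to X$ and numbers $a_i\in\Q$, for $1\leq i\leq n$, such that for every morphism $h\colon Z\to X$
the spaces $H^*_c(Z,h^*E)$ and $H^*_c(Z,h^*E^\vee)$ are finite dimensional and
$$\chi_c(Z,h^*E)=\chi_c(Z,h^*E^\vee)=\sum_i a_i\,\chi_c(Z\times_XX_i).$$
If $Z$ is smooth, this number is also the Euler characteristic of $H^*_\rig(Z,h^*E)$.
\end{thm}

\begin{proof}
The field $K$ is finite over $K_0$. Restriction of scalars preserves rigid cohomology, logarithmic extensions and the set of their exponents.
It multiplies dimensions by $[K:K_0]$. So we may assume that $\V=W$.

By excision and noetherian induction, it is enough to prove the theorem over some nonempty open subset of $X$.
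So we may replace $X$ by the open subset $U$ of \ref{wildchar}. Put $Z'=Z\times_UU'$.
Stratify $Z$ so that the strata and their reduced inverse images in $Z'$ are smooth and affine.
Lemma \ref{quotient} and Theorem \ref{main} give the finiteness, and
\begin{align*}
\chi_c(Z,h^*E)&=\frac1{|G|}\sum_{g\in G}\Tr(g\,|\,H_c^*(Z',E))
=\frac1{|G|}\sum_{g\in G}c(g)\Tr(g\,|\,H_c^*(Z',\Q_\ell))\\
&=\sum_Ha_H\,\chi_c(Z'/H)=\sum_Ha_H\,\chi_c\bigl(Z\times_U(U'/H)\bigr).
\end{align*}
The third equality follows from \ref{datum}.3 and Frobenius reciprocity. The same computation applies to $E^\vee$.

The last assertion follows from duality when $Z$ is affine. The general case follows by inclusion and exclusion over a finite affine covering.
\end{proof}

\begin{dfn}\label{model}
We use the operations on overholonomic complexes over realizable varieties (see \cite[\S2]{C}).
For such a complex $\E$ on $Z$, we denote by $\chi(Z,\E)$ the Euler characteristic of its pushforward to the point.

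A \emph{numerical model} of an overholonomic complex $\E$ on $X$ is a finite formal sum $\sum a_i[X_i]$,
with $a_i\in\Q$ and $\pi_i\colon X_i\to X$ morphisms of varieties, such that
$$\chi(Z,h^!\E)=\sum_ia_i\,\chi_c(Z\times_XX_i)\qquad\text{for every }h\colon Z\to X.$$
A numerical model of an isocrystal $E$ is defined in the same way, using $\chi_c(Z,h^*E)$.
The \emph{virtual sheaf} of the model is $\sum a_i[\R\pi_{i!}\F_\ell]$.
\end{dfn}

\begin{thm}\label{artinD}
Every complex having potentially $\Sigma$-unipotent monodromy, in the sense of \cite[3.2.5]{C},
has a numerical model in which the $\pi_i$ are quasi-finite.
The overholonomic complexes which have a numerical model are stable under shifts, cones, extraordinary pullbacks and pushforwards.
\end{thm}

\begin{proof}
In the second assertion, only the case of pushforwards needs a comment.
By the base change isomorphism \cite[1.3.10]{AC}, a model of $\E$ on $X$, composed with $f\colon X\to X'$, is a model of $f_+\E$.

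For the first assertion, we reduce by the localization triangles to the case where $X$ is smooth of pure dimension $d$ and $\E=\sp_+E$,
for an isocrystal $E$ having potentially $\Sigma$-unipotent monodromy. By Theorem \ref{artin}, it is enough to show that
$$\chi(Z,h^!\E)=(-1)^d\chi_c(Z,h^*E).$$
Both sides are additive over stratifications of $Z$.
By \cite{Ke1}, we may therefore assume that there is a finite \'etale morphism $b\colon Z\to\mathbb A^r$.
We have $h^!\E=\sp_+(h^*E)[r-d]$.
The functor $b_+$ preserves isocrystals. Under $\sp_+$ it corresponds to $b_*$, since both are left adjoint to the pullback.
Finally, on $\mathbb A^r\subset\widehat{\mathbb P}^r$, the pushforward of $\sp_+(b_*h^*E)$ to the point is its de Rham cohomology shifted by $r$.
This de Rham cohomology is $H^*_\rig(\mathbb A^r,b_*h^*E)=H^*_\rig(Z,h^*E)$.
We conclude by the last assertion of Theorem \ref{artin}.
\end{proof}

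\subsection{Irregularity, characteristic cycle and Swan class}\label{conseq}

A positive multiple of a virtual sheaf is the class of a constructible complex of $\F_\ell$-modules.
So the $\ell$-adic results quoted below apply to virtual sheaves.

\begin{lem}\label{irr}
Let $E$ be as in \ref{artin}, and let $F$ be the virtual sheaf of a numerical model of $E$.
Let $h\colon C\to X$ be a morphism from a smooth connected curve, and let $v$ be a closed point of the smooth compactification $\overline C$.
Then $\Irr_v(h^*E)=\Sw_v(h^*F)$.
\end{lem}

\begin{proof}
We follow \cite[Lemma 3.3]{SY}. Taking a point for $Z$, we see that $E$ and $F$ have the same rank at every point.
Shrink $C$ so that $v\notin C$ and the sheaves occurring in $h^*F$ are lisse.
At each point of $\overline C\setminus C$, some finite separable extension of the local field makes $h^*F$ unramified and $h^*E$ $\Sigma$-unipotent.
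By weak approximation there is a finite separable covering $\overline C{}'\to\overline C$, of some degree $m$,
which is \'etale above $v$ and which dominates these local extensions above the other points of $\overline C\setminus C$.
Let $C'$ be the inverse image of $C$.

Every $p$-adic exponent of $E|_{C'}$ or of its endomorphism module has a nonzero integral multiple in $\widetilde\Sigma$, and so does every difference of exponents.
So none of them is a Liouville number, and the index theorem \cite{CM} applies.
Together with the Grothendieck--Ogg--Shafarevich formula, it gives
$$m\Irr_v(h^*E)=\rk(h^*E)\,\chi_c(C')-\chi_c(C',E)=\rk(h^*F)\,\chi_c(C')-\chi_c(C',F)=m\Sw_v(h^*F).\qedhere$$
\end{proof}

\begin{cor}\label{deligne}
Let $E$ and $E'$ be two overconvergent isocrystals on a variety $X$, having potentially $\Sigma$-unipotent monodromy.
Suppose that they have the same rank, and that their pullbacks to any smooth curve have the same irregularity at each point at infinity.
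Then $\chi_c(X,E)=\chi_c(X,E')$.
In particular, if $E$ has constant rank and no irregularity along any curve, then $\chi_c(X,E)=\rk(E)\chi_c(X)$.
\end{cor}

\begin{proof}
By Lemma \ref{irr}, the two virtual sheaves have the same ranks and the same Swan conductors along all curves.
By a theorem of H.~Kato \cite[Theorem 0.2]{HK1}, two constructible complexes with this property have the same Euler characteristic.
\end{proof}

\begin{dfn}\label{defCC}
Let $X$ be a smooth variety of pure dimension, and let $\E$ be an overholonomic complex on $X$ which has a numerical model $\sum a_i[X_i]$. We put
$$\CC(\E)=\sum_ia_i\,\CC(\R\pi_{i!}\F_\ell),$$
where the cycles on the right are Saito's characteristic cycles \cite{Sa}.
This is a conical cycle of dimension $\dim X$ on $T^*X$, with rational coefficients.

By a theorem of Saito and Yatagawa \cite[Proposition 3.4]{SY}, two constructible complexes whose pullbacks to every variety have the same $\chi_c$
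have the same characteristic cycle, even when the coefficient fields differ. So $\CC(\E)$ depends neither on the model nor on $\ell$.
It is additive on exact triangles.

When $X$ is a connected curve, we define the \emph{conductors} $a_v(\E)$ by
$$\CC(\E)=-r\,T^*_XX-\sum_va_v(\E)\,T^*_vX.$$
Let $j$ be the inclusion of a dense open subset, and let $E$ be an isocrystal on it having potentially $\Sigma$-unipotent monodromy.
By Lemma \ref{irr}, the conductor of $j_+\sp_+E[-1]$ is $\rk(E)+\Irr_v(E)$ at a point $v$ outside the open subset, and $0$ at the other points.
The module $v_+K$ has conductor $-1$ at $v$.
By d\'evissage, this expresses the conductors of any complex having potentially $\Sigma$-unipotent monodromy, for instance of any overholonomic $F$-complex,
in terms of ranks and $p$-adic irregularities.
\end{dfn}

\begin{thm}\label{CCthm}
Let $X$ be a smooth variety of pure dimension $d$, and let $\E$ be a complex on $X$ having potentially $\Sigma$-unipotent monodromy.
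There is a closed conical subset $\Lambda\subset T^*X$ of pure dimension $d$, containing the support of $\CC(\E)$, such that the following hold.
\begin{enumerate}
\item (Index formula.) If $X$ is projective, then $\chi(X,\E)=(\CC(\E),T^*_XX)_{T^*X}$.
\item (Pullback.) If $h\colon Z\to X$ is a properly $\Lambda$-transversal morphism of smooth varieties, then $\CC(h^!\E)=h^!\CC(\E)$, with the notation of \cite[\S7]{Sa}.
\item (Milnor formula.) Let $f\colon X\to C$ be a projective morphism to a smooth curve, whose characteristic points with respect to $\Lambda$ are isolated.
Then, for every closed point $v$ of $C$,
$$-a_v(f_+\E)=\sum_{f(x)=v}(\CC(\E),df)_{T^*X,x}.$$
\end{enumerate}
\end{thm}

\begin{proof}
Let $F$ be the virtual sheaf of a model of $\E$, which exists by Theorem \ref{artinD}.
Let $\Lambda$ be the union of the singular supports of the complexes $\R\pi_{i!}\F_\ell$.
We have $\chi(X,\E)=\chi_c(X,F)$. Moreover $h^*F$ and $\R f_*F$ are the virtual sheaves of models of $h^!\E$ and $f_+\E$.
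The three assertions thus follow by linearity from the index formula, the pullback formula and the Milnor formula of \cite[7.13, 7.6, 5.9]{Sa}.
\end{proof}

\begin{cor}\label{GOS}
Let $X$ be a subvariety of a smooth connected projective variety $P$, with closure $\overline X$.
Let $E$ be an overconvergent isocrystal of rank $r$ on $X$, having potentially $\Sigma$-unipotent monodromy.
Let $F$ be the virtual sheaf of a model of $E$, and let $F_0$ be the constant sheaf on $X$, both extended by zero to $P$.
Then the cycle $r\CC(F_0)-\CC(F)$ does not depend on the model, and it is supported above $\overline X\setminus X$.
Its intersection with the zero section is a class $\Sw(E)\in\mathrm{CH}_0(\overline X\setminus X)_\Q$, and
$$\chi_c(X,E)=r\,\chi_c(X)-\deg\Sw(E).$$
\end{cor}

\begin{proof}
The independence is proved as in \ref{defCC}, and the formula follows from the index formula. It remains to check the support.
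We may assume that $\V=W$, and we use the model constructed in the proof of \ref{artin}.
For each stratum $U$ we take the closure in $P$ as compactification.

On $U$, the Brauer character of $F$ at a $p$-element $g\in G$ is $c(g)$.
If $g$ fixes a point of $Y_1$ lying above $X$, then $c(g)=r$.
This follows from the proof of \ref{constant}.3, which applies above all of $X$ because $E$ is defined there.
So $F$ and $rF_0$ have the same wild ramification at every point of $X$. They both vanish outside $\overline X$.
By the main theorem of \cite{HK2}, the characteristic cycle of a constructible complex is determined, near a point, by its wild ramification at that point.
Hence the two cycles agree outside $\overline X\setminus X$.
\end{proof}

\begin{thebibliography}{SGA5}
\small

\bibitem[Ab]{Ab} T.~Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, \emph{J. Amer. Math. Soc.} 31 (2018).

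\bibitem[AC]{AC} T.~Abe and D.~Caro, Theory of weights in $p$-adic cohomology, \emph{Amer. J. Math.} 140 (2018).

\bibitem[AE]{AE} T.~Abe and H.~Esnault, A Lefschetz theorem for overconvergent isocrystals with Frobenius structure, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).

\bibitem[Be]{Be} A.~Beilinson, On the crystalline period map, \emph{Camb. J. Math.} 1 (2013); arXiv:1111.3316.

\bibitem[B1]{B1} P.~Berthelot, Dualit\'e de Poincar\'e et formule de K\"unneth en cohomologie rigide, \emph{C. R. Acad. Sci. Paris} 325 (1997).

\bibitem[B2]{B2} P.~Berthelot, Introduction \`a la th\'eorie arithm\'etique des $\D$-modules, \emph{Ast\'erisque} 279 (2002).

\bibitem[BO]{BO} P.~Berthelot and A.~Ogus, $F$-isocrystals and de Rham cohomology I, \emph{Invent. Math.} 72 (1983).

\bibitem[C]{C} D.~Caro, Unipotent monodromy and arithmetic $\D$-modules, arXiv preprint (2014).

\bibitem[CT]{CT} D.~Caro and N.~Tsuzuki, Overholonomicity of overconvergent $F$-isocrystals over smooth varieties, \emph{Ann. of Math.} 176 (2012).

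\bibitem[CM]{CM} G.~Christol and Z.~Mebkhout, Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques III, \emph{Ann. of Math.} 151 (2000); IV, \emph{Invent. Math.} 143 (2001).

\bibitem[dJ1]{dJ1} A.~J.~de Jong, Smoothness, semi-stability and alterations, \emph{Publ. Math. IH\'ES} 83 (1996).

\bibitem[dJ2]{dJ2} A.~J.~de Jong, Families of curves and alterations, \emph{Ann. Inst. Fourier} 47 (1997).

\bibitem[EP]{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[GK]{GK} E.~Grosse-Kl\"onne, Rigid analytic spaces with overconvergent structure sheaf, \emph{J. Reine Angew. Math.} 519 (2000).

\bibitem[Gu]{Gu} N.~Guo, Wildly compatible systems and six operations, arXiv:1801.06065.

\bibitem[Il]{Il} L.~Illusie, Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e, d'apr\`es P.~Deligne, \emph{Ast\'erisque} 82--83 (1981).

\bibitem[IT]{IT} L.~Illusie and M.~Temkin, Gabber's modification theorem (absolute case), Expos\'e VIII, \emph{Ast\'erisque} 363--364 (2014).

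\bibitem[HK1]{HK1} H.~Kato, Wild ramification and restrictions to curves, arXiv:1611.07642.

\bibitem[HK2]{HK2} H.~Kato, Wild ramification, the nearby cycle complexes, and the characteristic cycles of $\ell$-adic sheaves, arXiv:1911.04737.

\bibitem[K1]{K1} K.~Kato, Logarithmic structures of Fontaine--Illusie, in \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press, 1989.

\bibitem[K2]{K2} K.~Kato, Toric singularities, \emph{Amer. J. Math.} 116 (1994).

\bibitem[KS]{KS} K.~Kato and T.~Saito, Ramification theory for varieties over a perfect field, \emph{Ann. of Math.} 168 (2008).

\bibitem[Ke1]{Ke1} K.~S.~Kedlaya, More \'etale covers of affine spaces in positive characteristic, \emph{J. Algebraic Geom.} 14 (2005).

\bibitem[Ke2]{Ke2} K.~S.~Kedlaya, Finiteness of rigid cohomology with coefficients, \emph{Duke Math. J.} 134 (2006).

\bibitem[Ke3]{Ke3} K.~S.~Kedlaya, Semistable reduction for overconvergent $F$-isocrystals IV, \emph{Compos. Math.} 147 (2011).

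\bibitem[Ke4]{Ke4} K.~S.~Kedlaya, \'Etale and crystalline companions I, \emph{\'Epijournal G\'eom. Alg\'ebrique} 6 (2022).

\bibitem[LS]{LS} B.~Le Stum, \emph{Rigid cohomology}, Cambridge Univ. Press, 2007.

\bibitem[LZ]{LZ} Q.~Lu and W.~Zheng, Compatible systems and ramification, arXiv:1801.03221.

\bibitem[OW]{OW} A.~Obus and S.~Wewers, Cyclic extensions and the local lifting problem, \emph{Ann. of Math.} 180 (2014).

\bibitem[Po]{Po} F.~Pop, The Oort conjecture on lifting covers of curves, \emph{Ann. of Math.} 180 (2014).

\bibitem[Sa]{Sa} T.~Saito, The characteristic cycle and the singular support of a constructible sheaf, \emph{Invent. Math.} 207 (2017).

\bibitem[SY]{SY} T.~Saito and Y.~Yatagawa, Wild ramification determines the characteristic cycle, arXiv:1604.01513.

\bibitem[SGA5]{SGA5} A.~Grothendieck et al., \emph{Cohomologie $\ell$-adique et fonctions $L$}, Lecture Notes in Math. 589, Springer, 1977.

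\bibitem[Sh1]{Sh1} A.~Shiho, Crystalline fundamental groups I, \emph{J. Math. Sci. Univ. Tokyo} 7 (2000).

\bibitem[Sh2]{Sh2} A.~Shiho, Crystalline fundamental groups II, \emph{J. Math. Sci. Univ. Tokyo} 9 (2002).

\bibitem[Sh3]{Sh3} A.~Shiho, On logarithmic extension of overconvergent isocrystals, \emph{Math. Ann.} 348 (2010).

\bibitem[Ts]{Ts} N.~Tsuzuki, Cohomological descent of rigid cohomology for proper coverings, \emph{Invent. Math.} 151 (2003).

\bibitem[Vi]{Vi} I.~Vidal, Courbes nodales et ramification sauvage virtuelle, \emph{Manuscripta Math.} 118 (2005).

\end{thebibliography}

\end{document}
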